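\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathpazo}
\usepackage[margin=2.2cm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate,1]{label=\textup{(\roman*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\EE}{\mathsf E}
\newcommand{\PP}{\mathsf P}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Prox}{\operatorname{Prox}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\scal}[2]{\langle #1\mid #2\rangle}
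\newcommand{\OO}{\mathrm O}

\title{\sffamily Linear parallel speedup for convex gradient and proximal iterations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A run of the proximal gradient method, of stochastic gradient descent, or of a
projection method consists of $N$ convex gradient steps, each of which waits
for the one before it. FISTA speeds up the decrease of the objective, but it
follows a different path. We show that the path itself can be accelerated, with
no assumption on minimizers. For any $N$ convex functions with $1$-Lipschitz
gradients on a Hilbert space, a randomized algorithm reproduces all $N$ iterates
to relative accuracy $\varepsilon$ with $\OO(N\log^2N\log(N/\varepsilon))$
gradient evaluations, arranged in $\OO(\sqrt N\log N\log(N/\varepsilon))$ rounds.

Up to logarithmic factors, $P$ processors thus give a speedup of
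$\min\{P,\sqrt N\}$, even when vector arithmetic is counted. We prove that this
is optimal, and that for general firmly nonexpansive operators no speedup beyond
a constant factor is possible.
\end{abstract}

\section{Introduction}

Throughout, $\HH$ is a real Hilbert space with scalar product
$\scal{\cdot}{\cdot}$ and norm $\norm{\cdot}$, the point $x_0$ lies in $\HH$,
and the functions $f_1,\dots,f_N\colon\HH\to\RR$ are subject to one hypothesis.

\begin{assumption}\label{a:1}
Each $f_k$ is convex and Fr\'echet differentiable, and $\nabla f_k$ is
$\beta_k$-Lipschitz continuous for a known $\beta_k\in\left]0,1\right]$.
\end{assumption}

Our problem is to compute the trajectory
\begin{equation}\label{e:traj}
\boxed{\;x_k=x_{k-1}-\nabla f_k(x_{k-1})\qquad(k=1,\dots,N).\;}
\end{equation}
Step sizes are absorbed in the functions. We write
\begin{equation}
B=\max\Big\{1,\sum_{k=1}^N\beta_k\Big\}\leq N
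\qquad\text{and}\qquad
\Delta=\max_{1\leq k\leq N}\norm{x_k-x_0}.
\end{equation}

\begin{example}\label{ex:1}
The proximity operator of a proper lower semicontinuous convex function is a
gradient step on its Moreau envelope, with $\beta_k=1$
\cite[Proposition~12.30]{BC}. Hence \eqref{e:traj} covers the following.
\begin{enumerate}
\item The forward-backward iteration of
$T=\Prox_{\gamma g}\circ(\Id-\gamma\nabla f)$, where $f$ and $g$ are convex,
$\nabla f$ is $\beta$-Lipschitz continuous, and $0<\gamma\leq1/\beta$.
\item Stochastic, incremental, and projected gradient descent on smooth convex
losses, with steps in the same range and for any given order of the data.
\item Projections onto closed convex sets in any given order, whether or not
the sets meet. Kaczmarz's method is a special case.
\item The unadjusted Langevin algorithm for a smooth convex potential. The
noise is drawn in advance and enters $f_k$ as a linear term.
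\end{enumerate}
\end{example}

The methods of Nesterov \cite{Nes} and of Beck and Teboulle (FISTA) \cite{BT}
achieve in about $\sqrt N$ steps the bound on function values for which the
forward-backward method needs $N$. Bauschke, Bui, and Wang \cite{BBW} asked what
remains of this theory when there is no minimizer, and they showed that the
values still reach the infimum. Their question on weak convergence of the
classical FISTA sequence has since been answered \cite{BFN,JR}, and objectives
that are unbounded below are treated in \cite{Sak}. These results replace the
original iteration by another one. Often, however, the original iterates are
what one wants. Without a minimizer, they have no limit that a different method
could aim for. In items (ii)--(iv) above, the function changes at every step and
the result depends on the whole history.

\emph{Our goal is to obtain the square-root gain of FISTA for the trajectory
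\eqref{e:traj} itself, while doing hardly more work than the sequential
recursion.}

We use the standard black-box model. In one \emph{round}, an algorithm evaluates
finitely many gradients $\nabla f_k(y)$. The pairs $(k,y)$ may depend on random
choices and on the answers of earlier rounds. Having $P$ processors means making
at most $P$ evaluations per round. The recursion \eqref{e:traj} uses $N$
evaluations and $N$ rounds. Our \textbf{main results} are these.
\begin{itemize}
\item Theorem~\ref{t:main} computes $\hat x_1,\dots,\hat x_N$ with
$\EE\max_k\norm{\hat x_k-x_k}^2\leq\varepsilon^2\Delta^2$. On $P$ processors,
the expected number of rounds is
\[
\OO\Big(\Big(\frac{N+B\log^2(2B)}{P}+\sqrt B\,\log(2B)\Big)
\log\frac{2B}{\varepsilon}\Big).
\]
No dimension, condition number, higher derivative, or relation between the
functions $f_k$ is involved.
\item Theorem~\ref{t:circuit} shows that counting all vector operations costs
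only further logarithmic factors.
\item Theorem~\ref{t:lower} shows that, when $\beta_k\equiv1$, every randomized
algorithm needs at least $\max\{N/(4P),\lfloor\sqrt N/2\rfloor\}$ rounds. The
complexity is therefore $N/P+\sqrt N$ up to logarithms, for every $P$. If the
steps are only assumed to be firmly nonexpansive, more than $N/4$ rounds are
needed, however large $P$ is.
\end{itemize}

\textbf{Earlier work.}
Parallel evaluation of recursions is the subject of time-parallel integration
\cite{Gan,LMT}. Multigrid in time has been applied to gradient and proximal
gradient iterations in \cite{AKD1,AKD2}. Newton-type methods for general
recursions are developed in \cite{Gon,Lim}, and the method of \cite{MMM}
reproduces sequential stochastic gradient descent to first order. We know of no
worst-case guarantee for these methods that gives a polynomial speedup under
Assumption~\ref{a:1} alone. Dimension-free guarantees are available for Picard
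iteration \cite{ACV,SL}. That iteration contracts on stretches where
$\sum\beta_k<1$, so its round bounds grow linearly with $B$ and give no gain
when $\beta_k\equiv1$. Mini-batch methods \cite{AZ,CSSS,GD} do parallelize
minimization, but they change the iterates.

A square root is familiar in the linear case. Chebyshev polynomials approximate
$N$th powers with degree about $\sqrt N$ \cite{SV}; see also \cite{Lub} for
Chebyshev acceleration of Picard iteration and \cite[Section~5]{FQSP} for
ordered products of positive contractions. For nonlinear steps, one may view
\eqref{e:traj} as an equation for a gradient plus a linear operator and think of
accelerated schemes such as \cite{CLO}. This suggests about $\sqrt N$ rounds,
but with all $N$ gradients evaluated in each, that is, work $N^{3/2}$. Our
contribution is to reach that depth with nearly linear work: each $\nabla f_k$
is evaluated only a polylogarithmic number of times on average.

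\textbf{The method.}
We run $R\approx B$ virtual copies of the trajectory, coupled by a momentum rule
that acts across the copies. The rule uses all dyadic time scales. It dissipates
enough energy to pay for estimating the $R$ gradients of $f_k$ from a few random
evaluations. These evaluations form a random set in an $N\times R$ grid, and one
of them waits for another only if it comes later in both coordinates. The number
of rounds is then the length of a longest increasing subsequence.

Several ingredients are borrowed. Gradient differences as control variates come
from \cite{JZ}, the use of momentum to pay for variance from \cite{AZ},
multilevel estimators from \cite{Gil,ZXG}, and momentum on several time scales
from \cite{LSZG}. That randomness makes dependence graphs shallow is a known
principle in parallel computing \cite{BFS}.

Section~\ref{s:aux} states three tools. Section~\ref{s:one} analyzes a single
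step of \eqref{e:traj}, and Section~\ref{s:par} chooses the momentum parameters.
The algorithm is in Section~\ref{s:main}, the lower bounds are in
Section~\ref{s:lower}, and Section~\ref{s:open} lists open problems. We write
$[n]=\{1,\dots,n\}$ and $\xi_+=\max\{\xi,0\}$. Constants in $\OO(\cdot)$ are
absolute.

\section{Auxiliary results}\label{s:aux}

For a differentiable convex function $f$, set
$D_f(u,v)=f(u)-f(v)-\scal{\nabla f(v)}{u-v}$. Expanding the definition gives
\begin{equation}\label{e:three}
\scal{\nabla f(y)-\nabla f(x)}{y-u}=D_f(y,x)-D_f(u,x)+D_f(u,y).
\end{equation}

\begin{lemma}[{\cite[Theorem~18.15]{BC}}]\label{l:breg}
If $f\colon\HH\to\RR$ is convex and $\nabla f$ is $\beta$-Lipschitz continuous,
then
\[
\frac1{2\beta}\norm{\nabla f(u)-\nabla f(v)}^2\leq D_f(u,v)
\leq\frac\beta2\norm{u-v}^2\qquad(u,v\in\HH).
\]
\end{lemma}

A \emph{chain} is a sequence of triples $(k,s,j)$ along which $k$ increases
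strictly and $s$ does not decrease. The next lemma is a version of Hammersley's
first-moment bound \cite{Ham}.

\begin{lemma}\label{l:chain}
Select each $(k,s,j)\in[N]\times[R]\times\{0,\dots,J\}$ independently with
probability $p_k$. Suppose that $R(J+1)\sum_kp_k\leq n$ and $\sqrt n\leq3R$.
Then the longest chain of selected triples has expected length at most
$50\sqrt n+1$.
\end{lemma}
\begin{proof} See Appendix~\ref{app:chain}. \end{proof}

The last tool serves only for the lower bounds. It adapts the arguments of
\cite{Nem,WS}, in which one hidden direction is revealed per round. An
\emph{oracle} is a Borel map $[N]\times\HH\to\HH$. The queries and the output of
an algorithm are measurable functions of its random seed and of earlier answers.

\begin{lemma}\label{l:hide}
Let $\HH=\ell^2$ with standard basis $(e_m)_{m\geq1}$, let $c>0$, and let
$\sigma_0\in\NN$. Suppose that an oracle $\mathcal O^\sigma$ is given for each
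integer sequence $\sigma=(\sigma_1,\dots,\sigma_n)$ with
$\sigma_0<\sigma_1<\dots<\sigma_n$. Suppose also that, for each $i\in[n]$, there
is an oracle $\mathcal O^{\sigma_1,\dots,\sigma_i}$ that depends only on
$\sigma_1,\dots,\sigma_i$ and agrees with $\mathcal O^\sigma$ at all $(k,y)$
such that
\begin{equation}\label{e:small}
\sup_{m\geq\sigma_i}|\scal{y}{e_m}|\leq c.
\end{equation}
Then, for every randomized algorithm with at most $q<n$ rounds, there is a
$\sigma$ for which, with probability at least $9/10$, the output on
$\mathcal O^\sigma$ satisfies \eqref{e:small} with $i=q+1$.
\end{lemma}
\begin{proof} See Appendix~\ref{app:hide}. \end{proof}

\section{One-step results}\label{s:one}

The one-step estimate for FISTA in \cite[Lemma~3.2]{BBW} measures distances from
the extrapolated point $x+(\tau-1)(x-x_-)$. We extrapolate over many lags, and
we compare with a point of the exact trajectory instead of a fixed point. The
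lemma below says that $R$ coupled copies can take one noisy gradient step
without moving away from the exact trajectory, apart from a term that measures
the quality of an initial guess $w$.

\begin{lemma}[one step, all copies]\label{l:step}
Let $f\colon\HH\to\RR$ be convex with $\beta$-Lipschitz continuous gradient,
where $\beta\in\left]0,1\right]$. Let $(\nu_r)_{r\geq0}$ be nonnegative numbers
with $\tau=\sum_rr\nu_r<+\infty$. Let $x,w,y_1,\dots,y_R\in\HH$, put $y_t=w$ for
$t\leq0$, and set $x^+=x-\nabla f(x)$, $g_t=\nabla f(y_t)$, and
\begin{equation}\label{e:zy}
z_t=y_t+\sum_{r\geq0}\nu_r(y_t-y_{t-r})\qquad(t\in[R]).
\end{equation}
Let $\hat g_1,\dots,\hat g_R$ be random vectors such that $\EE\hat g_t=g_t$ and
\begin{equation}\label{e:var}
\sum_{t=1}^R\EE\norm{\hat g_t-g_t}^2
\leq\frac1\beta\sum_{t=1}^R\sum_{r\geq0}\nu_r\norm{g_t-g_{t-r}}^2.
\end{equation}
Then
\begin{equation}\label{e:step}
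\sum_{t=1}^R\EE\norm{z_t-\hat g_t-x^+}^2+2\sum_{t=1}^RD_f(y_t,x)
\leq\sum_{t=1}^R\norm{z_t-x}^2+2\tau D_f(w,x).
\end{equation}
\end{lemma}

\begin{proof}
Set $\delta_t=g_t-\nabla f(x)$ and $\Phi=D_f(\cdot,x)\geq0$. Since $\hat g_t$ is
unbiased,
\begin{equation}\label{e:expand}
\EE\norm{z_t-\hat g_t-x^+}^2=\norm{z_t-x}^2-2\scal{\delta_t}{z_t-x}
+\norm{\delta_t}^2+\EE\norm{\hat g_t-g_t}^2.
\end{equation}
We use \eqref{e:three} with $u=x$ and with $u=y_{t-r}$. By Lemma~\ref{l:breg}
and $\beta\leq1$,
\begin{align*}
2\scal{\delta_t}{y_t-x}&\geq2\Phi(y_t)+\norm{\delta_t}^2,\\
2\scal{\delta_t}{y_t-y_{t-r}}&\geq2\Phi(y_t)-2\Phi(y_{t-r})
+\beta^{-1}\norm{g_t-g_{t-r}}^2.
\end{align*}
Because $\Phi\geq0$, we have
$\sum_{t=1}^R\Phi(y_{t-r})\leq r\Phi(w)+\sum_{t=1}^R\Phi(y_t)$ for every $r$.
Together with \eqref{e:zy}, these inequalities give
\[
\sum_{t=1}^R\big(2\scal{\delta_t}{z_t-x}-\norm{\delta_t}^2\big)
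\geq2\sum_{t=1}^R\Phi(y_t)-2\tau\Phi(w)
+\frac1\beta\sum_{t=1}^R\sum_{r\geq0}\nu_r\norm{g_t-g_{t-r}}^2.
\]
Now sum \eqref{e:expand} over $t$ and apply \eqref{e:var}.
\end{proof}

The vectors $\hat g_t$ may be correlated with each other in any way. We shall
use this freedom by letting one evaluation serve many copies.

\section{The parameter sequence}\label{s:par}

We need a sequence $(\nu_r)_{r\geq0}$ with $\tau\leq R/2$ for which
\eqref{e:var} can be met with very few evaluations. From now on,
\begin{equation}\label{e:par}
J=\max\{6,\lceil\log_2B\rceil\},\qquad R=2^J,\qquad\Lambda=\frac{R}{2(J+1)}.
\end{equation}
For $0\leq j\leq J$, let $\pi_j$ be the geometric distribution on $\NN$ with
mean $2^j$, and define
\begin{equation}\label{e:nu}
\pi_j(r)=\frac1{1+2^j}\Big(\frac{2^j}{1+2^j}\Big)^r,\qquad
\boxed{\;\nu_r=\Lambda\sum_{j=0}^J2^{-j}\pi_j(r).\;}
\end{equation}
Then $\tau=\Lambda(J+1)=R/2$.

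Consider sequences $(a_t)_{t\in[R]}$ in $\HH$, extended by $0$ for $t\leq0$. A
real formal power series $\sum_n\varphi(n)S^n$ acts on them by convolution, with
$(Sa)_t=a_{t-1}$. A series with nonzero constant term is invertible. Put
$\partial=1-S$ and
\begin{equation}\label{e:EM}
E_j=(1+2^j\partial)^{-1}=\sum_{r\geq0}\pi_j(r)S^r,\qquad
M=\Big(1+\Lambda\sum_{j=0}^J2^{-j}(1-E_j)\Big)^{-1}.
\end{equation}
With this notation, \eqref{e:zy} is equivalent to
\begin{equation}\label{e:yM}
(y_t-w)_{t\in[R]}=M\big((z_t-w)_{t\in[R]}\big).
\end{equation}
Finally, set
\[
F_0=1,\qquad F_j=\tfrac12E_{j-1}\quad(0<j<J),\qquad
F_J=\tfrac12E_{J-1}+R^{-1}\partial^{-1}.
\]
Let $\varphi_j(n)$ and $\kappa_j(n)$ be the coefficients of $S^n$ in $F_j$ and
in $MF_j$, respectively.

\begin{lemma}\label{l:filters}
The following hold.
\begin{enumerate}
\item\label{i:id} $\sum_{j=0}^JF_j(1-E_j)=1$.
\item\label{i:l2} $\sum_{n=0}^{R-1}\varphi_j(n)^2\leq3\cdot2^{-j}$ for
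$0\leq j\leq J$.
\item\label{i:rec} There are a square matrix $W$ of order $J+3$ and vectors
$a,b_0,\dots,b_J\in\RR^{J+3}$ such that $\kappa_j(n)=a^{\mathsf T}W^nb_j$ for
all $j$ and all $n\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{i:id}: We have $1-E_j=2^j\partial E_j$. Hence
$E_{j-1}-E_j=2^{j-1}\partial E_{j-1}E_j=\frac12E_{j-1}(1-E_j)$ and
$E_J=R^{-1}\partial^{-1}(1-E_J)$. Substitute these in
$1=(1-E_0)+\sum_{j=1}^J(E_{j-1}-E_j)+E_J$.

\ref{i:l2}: The case $j=0$ is clear. For $j\geq1$, we have
$\sum_r\pi_{j-1}(r)^2=(1+2^j)^{-1}\leq2^{-j}$, which settles $0<j<J$. All
coefficients of $\partial^{-1}$ equal $1$. So, by the triangle inequality, the
sum for $j=J$ is at most $(\frac12R^{-1/2}+R^{-1/2})^2\leq3/R$.

\ref{i:rec}: Let $\Pi=\prod_{j=0}^J(1+2^j\partial)$. Both
$\partial\,\Pi\,M^{-1}$ and $\partial\,\Pi\,F_j$ are polynomials in $S$ of degree
at most $J+2$, and the first has a nonzero constant term. The product of the
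first with $MF_j$ is the second. Thus, for $n\geq J+3$, the number $\kappa_j(n)$
is a linear combination of its $J+2$ predecessors, with coefficients independent
of $j$ and $n$. The vector $(\kappa_j(n),\dots,\kappa_j(n+J+2))$ therefore
evolves by a fixed matrix $W$. Let $b_j$ be its value at $n=0$, and let $a$ be
the first unit vector.
\end{proof}

\begin{lemma}[a sparse estimator]\label{l:est}
Let $\beta\in\left]0,1\right]$ and $p=3\beta/\Lambda$. Then $p\leq1$. Let
$g_0,\dots,g_R\in\HH$ and put $g_t=g_0$ for $t<0$. Independently for each
$(s,j)\in[R]\times\{0,\dots,J\}$, draw a lag $r$ from $\pi_j$, and set
$d_{s,j}=(g_s-g_{s-r})/p$ with probability $p$ and $d_{s,j}=0$ otherwise. Then
\begin{equation}\label{e:est}
\hat g_t=g_0+\sum_{j=0}^J\sum_{s=1}^t\varphi_j(t-s)\,d_{s,j}\qquad(t\in[R])
\end{equation}
satisfies $\EE\hat g_t=g_t$ and \eqref{e:var}, with $(\nu_r)$ as in \eqref{e:nu}.
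\end{lemma}

\begin{proof}
Since $J\geq6$, we have $p\leq6(J+1)2^{-J}\leq1$. The mean of $d_{s,j}$ is
$\sum_r\pi_j(r)(g_s-g_{s-r})$, which is the $s$th term of
$(1-E_j)\big((g_t-g_0)_{t\in[R]}\big)$. So Lemma~\ref{l:filters}\ref{i:id} gives
$\EE\hat g_t=g_t$. By independence and Lemma~\ref{l:filters}\ref{i:l2},
\[
\sum_{t=1}^R\EE\norm{\hat g_t-g_t}^2
\leq\sum_{s=1}^R\sum_{j=0}^J3\cdot2^{-j}\,\EE\norm{d_{s,j}}^2
=\frac3p\sum_{s=1}^R\sum_{j=0}^J2^{-j}\sum_{r\geq0}\pi_j(r)\norm{g_s-g_{s-r}}^2.
\]
As $3/p=\Lambda/\beta$, this is \eqref{e:var}.
\end{proof}

On average, \eqref{e:est} uses $R(J+1)p=6(J+1)^2\beta$ gradient differences to
estimate all $R$ gradients.

\section{Accelerating the trajectory}\label{s:main}

A \emph{guess} is a vector $\mathbf w=(w_k)_{k\in[N]}\in\HH^N$, where $w_k$ is
meant to approximate $x_{k-1}$. We measure its error by
\[
\mathcal E(\mathbf w)=\sum_{k=1}^ND_{f_k}(w_k,x_{k-1}).
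\]
Set $p_k=3\beta_k/\Lambda$, and let $m_t$ be the sum of the first $t$
coefficients of $M$.

\begin{algorithm}[one sweep]\label{alg:sweep}
The input is a guess $\mathbf w$.
\begin{enumerate}[label=\arabic*.]
\item Evaluate all $\nabla f_k(w_k)$ and set
$\bar x_k=x_0-\sum_{i\leq k}\nabla f_i(w_i)$ for $0\leq k\leq N$.
\item Independently for each $(k,s,j)\in[N]\times[R]\times\{0,\dots,J\}$, declare
it a \emph{task} with probability $p_k$ and draw a lag $r(k,s,j)$ from $\pi_j$.
\item Put $y_{t,k}=w_k$ for $t\leq0$. By recursion on $k$, define
\begin{align}
y_{t,k}&=w_k+m_t(\bar x_{k-1}-w_k)
-\sum_{\substack{\text{tasks }(i,s,j)\\ i<k,\ s\leq t}}\kappa_j(t-s)\,d_{i,s,j}
&&(t\in[R]),\label{e:y}\\
d_{k,s,j}&=\frac{\nabla f_k(y_{s,k})-\nabla f_k(y_{s-r(k,s,j),k})}{p_k}
&&((k,s,j)\text{ a task}).\label{e:d}
\end{align}
\item Return $\mathbf w^+$, where $w_k^+=R^{-1}\sum_{t=1}^Ry_{t,k}$.
\end{enumerate}
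\end{algorithm}

The recursion in step 3 defines the vectors but does not prescribe the order in
which they are computed. Only the points $y_{t,k}$ that occur in \eqref{e:d} are
ever formed. Indeed, averaging \eqref{e:y} gives
\begin{equation}\label{e:wplus}
w_k^+=w_k+\Big(\frac1R\sum_{t=1}^Rm_t\Big)(\bar x_{k-1}-w_k)
-\sum_{\substack{\text{tasks }(i,s,j)\\ i<k}}
\Big(\frac1R\sum_{t=s}^R\kappa_j(t-s)\Big)d_{i,s,j}.
\end{equation}

\begin{proposition}\label{p:sweep}
For every guess $\mathbf w$, Algorithm~\ref{alg:sweep} has these properties.
\begin{enumerate}
\item\label{i:half} $\EE\,\mathcal E(\mathbf w^+)\leq\frac12\mathcal E(\mathbf w)$.
\item\label{i:work} The expected number of tasks is at most $n=6(J+1)^2B$.
\item\label{i:depth} It can be run in a number of rounds whose expectation is at
most $50\sqrt n+2$.
\end{enumerate}
\end{proposition}

\begin{proof}
\ref{i:half}: A lag $r\geq s$ has the same effect as $r=s$, so all random vectors
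below take finitely many values. Put $d_{k,s,j}=0$ if $(k,s,j)$ is not a task.
For $t\in[R]$, define $z_{t,0}=x_0$ and
\[
z_{t,k}=z_{t,k-1}-\hat g_{t,k},\qquad
\hat g_{t,k}=\nabla f_k(w_k)+\sum_{j=0}^J\sum_{s=1}^t\varphi_j(t-s)\,d_{k,s,j}.
\]
Then
\[
z_{t,k-1}-w_k=\bar x_{k-1}-w_k
-\sum_{i<k}\sum_{j=0}^J\sum_{s=1}^t\varphi_j(t-s)\,d_{i,s,j}.
\]
Applying $M$ in the variable $t$ and comparing with \eqref{e:y}, we see that
$(y_{t,k})_t$, $(z_{t,k-1})_t$, and $w_k$ satisfy \eqref{e:yM}, and hence
\eqref{e:zy}.

Fix $k$ and condition on all draws with first index smaller than $k$. This
determines $y_{t,k}$ and $z_{t,k-1}$ for \emph{every} $t$, and the draws with
first index $k$ are independent of it. So $(\hat g_{t,k})_t$ is the estimator of
Lemma~\ref{l:est} for the fixed sequence $g_t=\nabla f_k(y_{t,k})$.
Lemma~\ref{l:step} applies with $x=x_{k-1}$, $x^+=x_k$, and $2\tau=R$. Taking
full expectations and using the convexity of $D_{f_k}(\cdot,x_{k-1})$, we obtain
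\[
\sum_{t=1}^R\EE\norm{z_{t,k}-x_k}^2+2R\,\EE D_{f_k}(w_k^+,x_{k-1})
\leq\sum_{t=1}^R\EE\norm{z_{t,k-1}-x_{k-1}}^2+R\,D_{f_k}(w_k,x_{k-1}).
\]
Sum over $k$. The squared distances telescope, and they vanish at $k=0$. Thus
$2R\,\EE\,\mathcal E(\mathbf w^+)\leq R\,\mathcal E(\mathbf w)$.

\ref{i:work}: The expectation equals $R(J+1)\sum_kp_k=6(J+1)^2\sum_k\beta_k$.

\ref{i:depth}: The \emph{height} of a task is the length of a longest chain of
tasks that ends with it. By \eqref{e:y}, the two points at which the task
$(k,s,j)$ evaluates $\nabla f_k$ depend only on step~1 and on tasks $(i,s',j')$
with $i<k$ and $s'\leq s$. All of those have smaller height. We may therefore
run step~1 in the first round and all tasks of height $\ell$ in round $\ell+1$.
Since $B\leq R$ and $J\geq6$, we have
$\sqrt n/R\leq\sqrt6\,(J+1)2^{-J/2}<3$. Lemma~\ref{l:chain} completes the proof.
\end{proof}

\begin{algorithm}\label{alg:main}
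Given $\varepsilon\in\left]0,1\right[$, let
$K=\lceil2\log_2(B/\varepsilon)\rceil$. Start from
$\mathbf w^0=(x_0,\dots,x_0)$ and perform $K$ sweeps with independent draws,
obtaining $\mathbf w^1,\dots,\mathbf w^K$. Return
\[
\hat x_k=x_0-\sum_{i\leq k}\nabla f_i(w_i^K)\qquad(k\in[N]).
\]
\end{algorithm}

\begin{theorem}\label{t:main}
Under Assumption~\ref{a:1}, the following hold for Algorithm~\ref{alg:main}.
\begin{enumerate}
\item\label{i:acc}
$\EE\max_{k\in[N]}\norm{\hat x_k-x_k}^2\leq\varepsilon^2\Delta^2$.
\item\label{i:cost} In expectation, it makes
$\OO\big((N+B\log^2(2B))\log(2B/\varepsilon)\big)$ gradient evaluations in
$\OO\big(\sqrt B\log(2B)\log(2B/\varepsilon)\big)$ rounds.
\item\label{i:P} For every $P\geq1$, it can be run on $P$ processors in an
expected number of rounds that is
\[
\OO\Big(\Big(\frac{N+B\log^2(2B)}{P}+\sqrt B\,\log(2B)\Big)
\log\frac{2B}{\varepsilon}\Big).
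\]
\end{enumerate}
\end{theorem}

\begin{proof}
\ref{i:acc}: Lemma~\ref{l:breg} gives $\mathcal E(\mathbf w^0)\leq B\Delta^2/2$.
Hence $\EE\,\mathcal E(\mathbf w^K)\leq2^{-K}B\Delta^2/2$ by
Proposition~\ref{p:sweep}\ref{i:half}. By Lemma~\ref{l:breg} again and the
Cauchy--Schwarz inequality,
\[
\max_k\norm{\hat x_k-x_k}
\leq\sum_{i=1}^N\norm{\nabla f_i(w_i^K)-\nabla f_i(x_{i-1})}
\leq\sum_{i=1}^N\sqrt{2\beta_iD_{f_i}(w_i^K,x_{i-1})}
\leq\sqrt{2B\,\mathcal E(\mathbf w^K)}.
\]
The expectation in \ref{i:acc} is thus at most
$2^{-K}B^2\Delta^2\leq\varepsilon^2\Delta^2$.

\ref{i:cost}: A sweep makes $N$ evaluations in step~1 and two per task. The
output takes one more round of $N$ evaluations. Now use
Proposition~\ref{p:sweep}\ref{i:work}\&\ref{i:depth} and $J=\OO(\log(2B))$.

\ref{i:P}: As in \cite{Bre}, split a round with $a$ evaluations into
$\lceil a/P\rceil\leq a/P+1$ rounds.
\end{proof}

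For many losses a gradient costs no more than a vector addition, so the linear
algebra in \eqref{e:y} has to be counted as well. Consider circuits with input
$x_0$ whose gates are of two kinds: $u\mapsto\nabla f_k(u)$, and
$(u,v)\mapsto\lambda u+\mu v$ with fixed reals $\lambda$ and $\mu$. The
\emph{size} is the number of gates, and the \emph{depth} is the length of a
longest path.

\begin{theorem}\label{t:circuit}
Algorithm~\ref{alg:main} is computed by a random circuit whose expected size and
expected depth are, respectively,
\[
\OO\big(N\log^5(2N)\log(2N/\varepsilon)\big)
\qquad\text{and}\qquad
\OO\big(\sqrt B\,\log^2(2N)\log(2N/\varepsilon)\big).
\]
The wiring and the coefficients depend only on $(\beta_k)_{k\in[N]}$, on
$\varepsilon$, and on the random draws.
\end{theorem}

\begin{proof}
It suffices to treat one sweep. Let $n'\leq NR(J+1)$ be the number of its tasks,
and note that $J=\OO(\log(2N))$. The vectors $\bar x_k$ and the sums in
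\eqref{e:wplus} are prefix sums, as is the final output. They take size
$\OO(N+n')$ and depth $\OO(\log(2N))$.

For the sums in \eqref{e:y} we use the dyadic decomposition known from range
searching \cite{Ben}. A \emph{dyadic rectangle} is a set
$I\times I'\subseteq[N]\times[R]$ whose two factors have the form
$\{u2^v+1,\dots,(u+1)2^v\}$ with $u,v\in\NN$. For each such rectangle that
contains the position $(i,s)$ of some task, form
\[
V_{I,I'}=\sum_{\substack{\text{tasks }(i,s,j)\\ (i,s)\in I\times I'}}
\big(W^{\max I'-s}b_j\big)\otimes d_{i,s,j}\ \in\ \HH^{J+3},
\]
adding the terms along balanced binary trees. Here $W$, $b_j$, and $a$ are as in
Lemma~\ref{l:filters}\ref{i:rec}. Each task lies in $\OO(\log^2(2N))$ dyadic
rectangles, so all these sums together take $\OO(n'\log^3(2N))$ gates.

The set $[k-1]\times[t]$ is a disjoint union of $\OO(\log^2(2N))$ dyadic
rectangles. By Lemma~\ref{l:filters}\ref{i:rec}, the contribution of one of them
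to the sum in \eqref{e:y} is $a^{\mathsf T}W^{t-\max I'}V_{I,I'}$, which is a
linear combination of $J+3$ vectors. Each of the at most $2n'$ required points
$y_{t,k}$ therefore takes $\OO(\log^3(2N))$ further gates. The size of a sweep is
$\OO(N+n'\log^3(2N))$, and $\EE n'=\OO(N\log^2(2N))$.

The rectangles used for a given task contain only tasks of smaller height. Once
those are finished, its two points are obtained in additional depth
$\OO(\log(2N))$. The depth bound now follows as in
Proposition~\ref{p:sweep}\ref{i:depth}.
\end{proof}

\begin{remark}\leavevmode
\begin{enumerate}
\item Small steps help. For stochastic gradient descent on $\beta$-smooth convex
losses with step size $1/(\beta\sqrt N)$, we have $B=\sqrt N$. The run is then
reproduced with $\OO(N\log(2N/\varepsilon))$ evaluations in about $N^{1/4}$
rounds, up to logarithms.
\item The circuit never uses the scalar product. It suffices that the maps
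$\Id-\nabla f_k$ be convex gradient steps for \emph{some} common scalar product,
in which the error is then measured. For example, the steps of the Gauss--Seidel
and multiplicative Schwarz methods for a symmetric positive definite system are
affine projections in the energy norm.
\item We have not optimized the constants, and we make no claim about running
times in practice.
\end{enumerate}
\end{remark}

We return to the setting of \cite{BBW}. The whole asymptotic behaviour of the
forward-backward method, including the choice of the limit, is now available in
about $\sqrt n$ rounds.

\begin{corollary}\label{c:fb}
Let $T$ be as in Example~\ref{ex:1}\textup{(i)}, with $g$ proper and lower
semicontinuous, and let $v$ be the element of least norm in
$\overline{\operatorname{ran}}(\Id-T)$. For each $n\geq2$, one can compute points
$u_n$ and $u_n'$ with an expected $\OO(n\log^3n)$ evaluations of $\nabla f$ and
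$\Prox_{\gamma g}$, in an expected $\OO(\sqrt n\log^2n)$ rounds, such that the
following hold almost surely.
\begin{enumerate}
\item $u_n-T^nx_0\to0$ and $u_n'-u_n\to v$.
\item If $f+g$ has a minimizer, then $(u_n)$ converges weakly to the same
minimizer as $(T^nx_0)$.
\item If $f+g$ has no minimizer, then $\norm{u_n}\to+\infty$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{t:main} with $N=2n$ and $\varepsilon=n^{-2}$, letting $f_k$
alternate between $\gamma f$ and the Moreau envelope of $\gamma g$. Put
$u_n=\hat x_{2n}$ and $u_n'=\hat x_{2n-2}$. All steps are nonexpansive, so
$\Delta\leq n\norm{Tx_0-x_0}+\gamma\norm{\nabla f(x_0)}$. The expected squared
errors are therefore summable in $n$. Hence $u_n-T^nx_0\to0$ and
$u_n'-T^{n-1}x_0\to0$ almost surely. It remains to recall three facts
\cite{BBR}, \cite[Section~5]{BBW}: $T^{n-1}x_0-T^nx_0\to v$; the sequence
$(T^nx_0)$ converges weakly to a minimizer if there is one; and
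$\norm{T^nx_0}\to+\infty$ otherwise.
\end{proof}

\section{Lower bounds}\label{s:lower}

In this section $\HH=\ell^2$. An instance consists of $x_0$ and of maps
$T_1,\dots,T_N$. The trajectory is $x_k=T_kx_{k-1}$, and the query $(k,y)$
returns $T_ky$. Let $\mathcal G$ be the class of instances with
$T_k=\Id-\nabla f_k$, where Assumption~\ref{a:1} holds with $\beta_k\equiv1$. Let
$\mathcal F\supseteq\mathcal G$ be the class in which each $T_k$ is firmly
nonexpansive.

An algorithm is \emph{accurate} on a class if, on each of its instances, the
output $\hat x$ satisfies $\norm{\hat x-x_N}\leq\Delta/7$ with probability at
least $2/3$. Take $\varepsilon=1/21$ in Algorithm~\ref{alg:main}, and stop it if
the number of evaluations or of rounds exceeds nine times its expectation. By
Markov's inequality, the result is accurate on $\mathcal G$.

\begin{theorem}\label{t:lower}
The following hold for all randomized algorithms, with costs measured in the
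worst case.
\begin{enumerate}
\item\label{i:lw} Accuracy on $\mathcal G$ requires more than $N/4$ evaluations.
\item\label{i:ld} Accuracy on $\mathcal G$ requires at least
$\lfloor\sqrt N/2\rfloor$ rounds.
\item\label{i:lf} Accuracy on $\mathcal F$ requires more than $N/4$ rounds.
\end{enumerate}
In \ref{i:ld} and \ref{i:lf}, any finite number of evaluations per round is
allowed.
\end{theorem}

\begin{proof}
\ref{i:lw}: Let $x_0=0$. Choose $k\in[N]$ and a sign uniformly at random, set
$f_k=\pm\scal{e_1}{\cdot}$, and let all other functions be zero. Then
$x_N=\mp e_1$ and $\Delta=1$. Suppose that at most $N/4$ evaluations are made.
Comparing with the run in which all functions are zero, we see that the index
$k$ is never queried with probability at least $3/4$. In that event the output is
independent of the sign. The error is then at least $1$ for one of the two
signs. So the failure probability, averaged over the instances, is at least
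$3/8>1/3$.

\ref{i:ld}: We may assume that $n=\lfloor\sqrt N/2\rfloor\geq1$. We use slowly
rotating rays, a device familiar from \cite{Hun}. Set $m=4n$ and $c=1/(40N)$,
and note that $nm\leq N$. Given $1=\sigma_0<\sigma_1<\dots<\sigma_n$, put
$v_i=e_{\sigma_i}$ and $x_0=u_0=v_0$. For $k=(i-1)m+l$, where $i\in[n]$ and
$l\in[m]$, set
\[
u_k=\cos\Big(\frac{l\pi}{2m}\Big)v_{i-1}+\sin\Big(\frac{l\pi}{2m}\Big)v_i,
\qquad
f_k(y)=\tfrac12\norm y^2-\tfrac12\big(\scal{y}{u_k}-2c\big)_+^2.
\]
For $k>nm$, set $f_k=0$. The function $\xi\mapsto\xi^2/2-(\xi-2c)_+^2/2$ has
derivative $\min\{\xi,2c\}$. So each $f_k$ is convex with $1$-Lipschitz gradient,
and $T_ky=(\scal{y}{u_k}-2c)_+u_k$ for $k\leq nm$.

The maps $T_k$ with $k\leq im$ depend only on $\sigma_1,\dots,\sigma_i$. If $y$
satisfies \eqref{e:small} and $im<k\leq nm$, then
$\scal{y}{u_k}\leq\sqrt2\,c$ and thus $T_ky=0$. Hence Lemma~\ref{l:hide}
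applies. For an algorithm with at most $n-1$ rounds, it provides an instance on
which $|\scal{\hat x}{v_n}|\leq c$ with probability at least $9/10$.

On the other hand, $x_k=\rho_ku_k$ for $k\leq nm$, where $\rho_0=1$,
$\rho_k\in[0,1]$, and
\[
\rho_k=\Big(\rho_{k-1}\cos\frac{\pi}{2m}-2c\Big)_+
\geq\rho_{k-1}-\frac{\pi^2}{8m^2}-2c.
\]
So $x_N=\rho_{nm}v_n$ with $\rho_{nm}\geq1-\pi^2/32-1/20>0.64$. Also
$\Delta\leq\sqrt2$, since all $x_k$ have nonnegative coordinates and norm at most
$1$. With probability at least $9/10$, the error exceeds $0.64-c>\Delta/7$.

\ref{i:lf}: Set $c=N^{-3/2}/100$ and $q=\lfloor N/4\rfloor$. Given
$N=\sigma_0<\sigma_1<\dots<\sigma_N$, put $v_i=e_i$ and $v_{N+i}=e_{\sigma_i}$
for $i\in[N]$. For $\eta\geq0$, define
\[
U_\eta y=\sum_{i=1}^{2N-1}\big(\scal{y}{v_i}-\eta\big)_+v_{i+1}.
\]
This map is nonexpansive, so $T_k=(\Id+U_c)/2$ is firmly nonexpansive. Take
$x_0=N^{-1/2}\sum_{i=1}^Nv_i$. As before, $\Delta\leq\sqrt2$. If $y$ satisfies
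\eqref{e:small}, then $U_cy$ involves only $\sigma_1,\dots,\sigma_i$, and so
Lemma~\ref{l:hide} applies. Let $Q$ be the projector onto the span of the
$v_{N+i}$ with $q<i\leq\lceil N/2\rceil$. For an algorithm with at most $q$
rounds, we obtain an instance on which $\norm{Q\hat x}\leq c\sqrt N\leq0.01$
with probability at least $9/10$.

Let $x'=((\Id+U_0)/2)^Nx_0$. Since $\norm{U_cy-U_0y}\leq c\sqrt{2N}$ for all
$y$, we have $\norm{x_N-x'}\leq Nc\sqrt{2N}/2\leq0.01$. The map $U_0$ shifts
nonnegative coordinates by one place. Therefore
$\scal{x'}{v_{N+i}}=N^{-1/2}\,\PP(\xi\geq i)$, where $\xi$ is binomial with
parameters $N$ and $1/2$. This probability is at least $1/2$ for
$i\leq\lceil N/2\rceil$, and $Q$ has rank at least $N/4$. Hence
$\norm{Qx'}\geq1/4$. With probability at least $9/10$, the error is at least
$0.23>\Delta/7$.
\end{proof}

Comparing \ref{i:lf} with Theorem~\ref{t:main} shows that the speedup does not
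come from averagedness of the steps. It uses the fact that each step has a convex
potential, although the trajectory as a whole need not minimize anything.

\section{Open problems}\label{s:open}

\begin{enumerate}[label=\textbf{P\arabic*}]
\item Can a deterministic algorithm achieve nearly linear work together with
about $\sqrt N$ rounds?
\item Which logarithmic factors in Theorem~\ref{t:main} are necessary? In
particular, are $\OO(N\log(1/\varepsilon))$ evaluations in
$\OO(\sqrt N\log(1/\varepsilon))$ rounds enough?
\item Does a similar speedup exist for mirror descent and for Bregman
projections?
\end{enumerate}

\appendix
\section{}\label{app:chain}
\begin{proof}[Proof of Lemma~\ref{l:chain}]
There are $\binom{R+\ell-1}{\ell}\leq(R+\ell)^\ell/\ell!$ nondecreasing sequences
of length $\ell$ in $[R]$. So the expected number of selected chains of length
$\ell$ is at most
\[
\frac{(R+\ell)^\ell}{\ell!}\,(J+1)^\ell
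\sum_{k_1<\dots<k_\ell}p_{k_1}\cdots p_{k_\ell}
\leq\frac{(R+\ell)^\ell(n/R)^\ell}{(\ell!)^2}
\leq\Big(\frac{e^2n}{\ell^2}+\frac{e^2n}{R\ell}\Big)^\ell,
\]
where we used $\ell!\geq(\ell/e)^\ell$. If $\ell\geq50\sqrt n$, the last bracket
is at most $e^2(1/2500+3/50)<1/2$. A selected chain of such a length $\ell$
therefore exists with probability at most $2^{-\ell}$. Bound the probability by
$1$ for the smaller values of $\ell\geq1$, and sum over $\ell$.
\end{proof}

\section{}\label{app:hide}
\begin{proof}[Proof of Lemma~\ref{l:hide}]
Add empty rounds so that there are exactly $q$, and regard the output as the only
query of round $q+1$. We choose $\sigma_1,\dots,\sigma_{q+1}$ one at a time,
along with a simulated run in which round $i$ is answered by
$\mathcal O^{\sigma_1,\dots,\sigma_i}$.

Suppose that $\sigma_1,\dots,\sigma_{i-1}$ have been chosen. The queries of round
$i$ in the simulated run are then determined by the seed. They form a finite
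subset of $\ell^2$, so almost surely they all satisfy \eqref{e:small} once
$\sigma_i$ is large enough. Hence we can fix an integer $\sigma_i>\sigma_{i-1}$
for which this holds with probability at least $1-1/(10n)$. After $\sigma_{q+1}$
has been chosen, complete $\sigma$ arbitrarily.

With probability at least $9/10$, all $q+1$ of these events occur. In that case,
induction on the rounds shows that the simulated run coincides with the run on
$\mathcal O^\sigma$ that has the same seed. Its output satisfies \eqref{e:small}
with $i=q+1$.
\end{proof}
\end{document}
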